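# The isoperimetric conjectures of Steiner and Fejes Tóth for convex polyhedra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove L. Fejes Tóth's conjectured lower bound for the isoperimetric quotient of a convex polyhedron in terms of its numbers of faces, edges and vertices. In particular, the regular icosahedron has the least surface area among convex polyhedra of given volume with at most 12 vertices, and even among those with at most 30 edges. This settles the remaining case of Steiner's conjecture of 1842 on the Platonic solids. We also prove stability with the optimal exponent for all five Platonic solids. In higher dimensions we obtain a bound for simplicial polytopes that is attained by the regular simplices, the cross-polytopes and the 600-cell.

## 1. Introduction

Among polygons with a given area and number of vertices, the regular one has the least perimeter. Indrei and Nurbekyan [IN] proved that the deficit in this inequality controls the variances of the side lengths and of the radii. Their estimate has since been refined [In, Bo] and applied to honeycombs [CM]. The Pólya–Szegő analogues of the polygonal inequality were proved recently [Wa, BBF2, Li].

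In three dimensions, the underlying inequality for a given number of vertices is itself an old conjecture. We prove it, together with its stability.

Throughout, polytopes are convex and have nonempty interior unless stated otherwise. If $P\subset\mathbb R^d$ has volume $V$ and surface area $S$, put
$$I(P)=S^d/V^{d-1}.$$

### Previous results

Steiner [St] conjectured in 1842 that each Platonic solid minimizes $I$ among polyhedra of its combinatorial type. The case of the tetrahedron goes back to Lhuilier, and Steiner proved the case of the octahedron.

Lindelöf [Ln] showed that, for given face normals, the best polyhedron is circumscribed about a sphere. Using this reduction, and completing an argument of Goldberg [Go], L. Fejes Tóth [FT1] proved that a polyhedron with $f$ faces satisfies
$$I(P)\ge 54(f-2)\tan\omega_f\,(4\sin^2\omega_f-1),\qquad \omega_k=\frac{\pi k}{6(k-2)}. \tag{1}$$
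This settles the cube and the dodecahedron.

Fejes Tóth conjectured the counterpart (4) below for a given number of vertices. He also conjectured the more general inequality (2), which he proved for polyhedra circumscribed about a sphere. See [FT2, FFK, Fo] for accounts of these problems. Lindelöf's reduction does not apply to them, because moving the face planes can create new vertices and edges.

For a given number of vertices, the minimizers were determined for $d+2$ vertices in $\mathbb R^d$ [BB] and for six vertices in $\mathbb R^3$ [BK]. To my knowledge, (2), (4) and the icosahedral case of Steiner's conjecture have remained open.

### New results

**Theorem 1.** *Let $f,v>2$ be real numbers and let $e=f+v-2$. Every convex polyhedron $P\subset\mathbb R^3$ with at most $f$ faces and at most $v$ vertices satisfies*
$$I(P)\ \ge\ 9e\,\sin\frac{\pi f}{e}\left(\tan^2\frac{\pi f}{2e}\,\tan^2\frac{\pi v}{2e}-1\right). \tag{2}$$
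*Equality holds if and only if $P$ is a Platonic solid with exactly $f$ faces and $v$ vertices.*

This proves Steiner's conjecture for all five solids at once. Taking $v=2f-4$ recovers (1).

**Theorem 2.** *A convex polyhedron with at most $e$ edges satisfies*
$$I(P)\ge \frac{9\sqrt3}{2}\,e\left(3\tan^2\Big(\frac\pi6+\frac\pi e\Big)-1\right). \tag{3}$$
*A convex polyhedron with at most $v$ vertices satisfies*
$$I(P)\ge \frac{27\sqrt3}{2}\,(v-2)\,(3\tan^2\omega_v-1). \tag{4}$$
*Equality holds exactly for the regular tetrahedron, octahedron and icosahedron, with $e=6,12,30$ and $v=4,6,12$ respectively.*

In particular, $S^3/V^2\ge 270\sqrt3\,(7-3\sqrt5)\approx136.46$ whenever $P$ has at most 30 edges, with equality only for the regular icosahedron.

The next result is the three-dimensional counterpart of the Indrei–Nurbekyan estimate for convex polygons. Let $\sigma_s^2(P)$ be the variance of the edge lengths. Let $\sigma_r^2(P)$ be the variance of the distances from the vertices to the centroid of the solid $P$. We write $d_H$ for the Hausdorff distance.

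**Theorem 3.** *Let $R$ be a Platonic solid of inradius 1, with $f$ faces and $v$ vertices. There is a constant $C$ such that every convex polyhedron $P$ with at most $f$ faces and at most $v$ vertices has a similar copy $P'$ with*
$$d_H(P',R)^2\le C\,\big(I(P)-I(R)\big). \tag{5}$$
*The exponent 2 is optimal. Moreover,*
$$\sigma_s^2(P)+\sigma_r^2(P)\le C\,(\operatorname{diam}P)^2\,\big(I(P)-I(R)\big). \tag{6}$$

For higher dimensions, let $s_d$ be the area of the unit sphere in $\mathbb R^d$. For $L\subset\mathbb R^{d-1}$ put
$$\Omega(L)=\int_L(1+|z|^2)^{-d/2}\,dz .$$
This is the solid angle that $L\times\{1\}$ subtends at the origin. Let $\Phi(a)$ be the value of $\Omega$ on a regular $(d-1)$-simplex of volume $a$ centered at $0$. Then $\Phi$ is an increasing bijection from $[0,\infty)$ onto $[0,s_d/2)$.

**Theorem 4.** *Every simplicial polytope $P\subset\mathbb R^d$, $d\ge3$, with at most $f$ facets satisfies*
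$$I(P)\ge d^{\,d-1}f\,\Phi^{-1}(s_d/f).$$
*Equality holds if and only if $P$ is regular and has exactly $f$ facets. In particular, up to similarity:*

- *the regular cross-polytope is the unique minimizer of $I$ among simplicial $d$-polytopes with at most $2^d$ facets;*
- *the regular 600-cell is the unique minimizer among simplicial 4-polytopes with at most 600 facets.*

### Method

We replace Lindelöf's reduction by a covering theorem (Theorem 5). In $\mathbb R^3$ it says that, after a common rescaling, each face can be replaced by a polygon in a tangent plane of the unit sphere, with no more sides and no larger area. These polygons need not fit together into a polyhedron. They do meet every ray from the origin, and that suffices for Fejes Tóth's solid angle estimate.

The construction is inspired by the triangle coverings of polygons due to Solynin and Zalgaller [SZ], and by the weighted side cells of Bogosel, Bucur and Fragalà [BBF1, BBF2]. We add two observations. First, the cones of the weighted cells cover all directions in every dimension. Second, the balancing condition needed for surface area is a linear eigenvalue problem, which the Perron–Frobenius theorem solves. The matrix involved is familiar from Alexandrov's proof of the Alexandrov–Fenchel inequality [Sc, §7.3].

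The convexity argument of Section 3 is essentially Fejes Tóth's. We give it in full because we need a quantitative form.

## 2. The covering theorem

Let $d\ge3$ and $n=d-1$, and write $|\cdot|$ for $n$-dimensional volume.

Let $K\subset\mathbb R^n$ be a polytope whose facets have outer unit normals $m_j$ and $(n-1)$-volumes $\ell_j$. For a nonempty compact convex set $L$, put
$$V_1(K,L)=\frac1n\sum_j\ell_j\max_{z\in L}\,m_j\cdot z .$$
Then $V_1(K,K)=|K|$. We use three classical facts [Sc, Ch. 7].

- **First variation.** If the $j$-th facet hyperplane of $K$ moves inward with speed $c_j\in\mathbb R$, the initial derivative of the volume is $-\sum_j\ell_jc_j$.
- **Brunn's theorem.** The $n$-th root of the volume of parallel hyperplane sections of a convex set in $\mathbb R^{n+1}$ is concave on the interval where the sections are nonempty. (All our sections are bounded.)
- **Minkowski's inequality.** $V_1(K,L)^n\ge|K|^{n-1}|L|$. If $|L|>0$, equality holds only when $K$ and $L$ are homothetic.

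Let $P\subset\mathbb R^d$ be a polytope with the origin in its interior. Its facets $F_i$ have volumes $A_i$ and outer unit normals $\nu_i$. They lie in the hyperplanes $\{X:\nu_i\cdot X=b_i\}$, where $b_i>0$.

Write $i\sim j$ if $F_i\cap F_j$ has dimension $d-2$. In that case let $\ell_{ij}$ be its $(d-2)$-volume, and let $\theta_{ij}\in(0,\pi)$ be the angle between $\nu_i$ and $\nu_j$. Put
$$m_{ij}=\frac{\nu_j-\cos\theta_{ij}\,\nu_i}{\sin\theta_{ij}},\qquad b_{ij}=\frac{b_j-\cos\theta_{ij}\,b_i}{\sin\theta_{ij}} .$$
Then $m_{ij}$ is a unit vector in $\nu_i^\perp$, and
$$F_i':=F_i-b_i\nu_i=\{z\in\nu_i^\perp:\ m_{ij}\cdot z\le b_{ij}\text{ for all }j\sim i\}.$$

**Theorem 5.** *There are a number $h\ge dV/S$ and real numbers $c_{ij}$, for $i\sim j$, such that the bounded and possibly empty sets*
$$L_i=\{z\in\nu_i^\perp:\ m_{ij}\cdot z\le c_{ij}\text{ for all }j\sim i\}$$
*have the following properties, where $K_i=h^{-1}F_i'$.*

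**(a)** *If $L_i\neq\emptyset$, then $V_1(K_i,L_i)\le|K_i|$. In all cases $|L_i|\le|K_i|$, with equality only if $L_i$ is a translate of $K_i$.*

**(b)** *Every ray from the origin meets one of the sets $\nu_i+L_i$.*

**(c)** *If $c_{ij},c_{ji}>0$, then $\theta_{ij}=\arctan c_{ij}+\arctan c_{ji}$.*

*Proof.* **Step 1: the weights.** Define a matrix $M$ by
$$(Mw)_i=\sum_{j\sim i}\ell_{ij}\,\frac{w_j-\cos\theta_{ij}\,w_i}{\sin\theta_{ij}} .$$
It is symmetric. Its off-diagonal entries are positive for $i\sim j$ and zero otherwise, and the adjacency graph of the facets is connected. Hence $\operatorname{diag}(A_i)^{-1}M$ becomes nonnegative and irreducible after adding a large multiple of the identity. By the Perron–Frobenius theorem, there are $\mu\in\mathbb R$ and weights $w_i>0$ with
$$(Mw)_i=\mu A_iw_i\quad\text{for all }i .$$
Since $(Mb)_i=\sum_{j\sim i}\ell_{ij}b_{ij}=nA_i$, symmetry gives
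$$\mu\sum_iA_iw_ib_i=b\cdot Mw=w\cdot Mb=n\sum_iA_iw_i .$$
Thus $\mu>0$. Define
$$h=\frac n\mu,\qquad c_{ij}=\frac{w_j/w_i-\cos\theta_{ij}}{\sin\theta_{ij}} .$$
The eigenvalue equation becomes
$$\sum_{j\sim i}\ell_{ij}c_{ij}=\frac{nA_i}{h}. \tag{7}$$

**Step 2: the bound on $h$.** Let $\delta_i(X)=b_i-\nu_i\cdot X$, and consider the convex sets
$$T_i=\Big\{X\in\mathbb R^d:\ 0\le\frac{\delta_i(X)}{w_i}\le\frac{\delta_j(X)}{w_j}\ \text{ for all }j\sim i\Big\}.$$
They cover $P$, because a point $X\in P$ lies in $T_i$ for any index $i$ that minimizes $\delta_i(X)/w_i$.

Write $X=z+(b_i-t)\nu_i$ with $z\in\nu_i^\perp$. Then $\delta_i(X)=t$, and for $j\sim i$,
$$\delta_j(X)=\sin\theta_{ij}\,(b_{ij}-m_{ij}\cdot z)+t\cos\theta_{ij}.$$
So the section of $T_i$ at depth $t\ge0$ is
$$\{z\in\nu_i^\perp:\ m_{ij}\cdot z\le b_{ij}-tc_{ij}\ \text{ for all }j\sim i\}.$$
These sections are bounded, as is $L_i$, because the vectors $m_{ij}$ positively span $\nu_i^\perp$.

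Let $A_i(t)$ be the volume of the section. We have $A_i(0)=A_i$, and the first variation formula with (7) gives $A_i'(0)=-nA_i/h$. By Brunn's theorem, $A_i(t)^{1/n}$ lies below its tangent at $0$ whenever the section is nonempty. Therefore
$$A_i(t)\le A_i\,(1-t/h)_+^{\,n}\qquad(t\ge0).$$
Integration shows that $T_i$ has volume at most $A_ih/d$. Summing over $i$ gives $V\le Sh/d$.

**Step 3: property (a).** If $L_i\ne\emptyset$, then (7) gives
$$V_1(K_i,L_i)\le\frac1{n\,h^{n-1}}\sum_{j\sim i}\ell_{ij}c_{ij}=\frac{A_i}{h^n}=|K_i| .$$
Minkowski's inequality now gives $|L_i|\le|K_i|$. In case of equality the two sets are homothetic and have the same volume, so they are translates.

**Step 4: property (b).** Given $\xi\ne0$, choose $i$ to maximize $\nu_i\cdot\xi/w_i$. The maximum is positive because $P$ is bounded. After rescaling $\xi$ we may therefore write $\xi=\nu_i+z$ with $z\in\nu_i^\perp$. For each $j\sim i$, maximality gives
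$$\frac{w_j}{w_i}\ge\nu_j\cdot\xi=\cos\theta_{ij}+\sin\theta_{ij}\ m_{ij}\cdot z .$$
This says that $m_{ij}\cdot z\le c_{ij}$. Hence $z\in L_i$.

**Step 5: property (c).** Write $\theta=\theta_{ij}$. By the definition of $c_{ij}$,
$$(\cos\theta+c_{ij}\sin\theta)(\cos\theta+c_{ji}\sin\theta)=\frac{w_j}{w_i}\cdot\frac{w_i}{w_j}=1 .$$
Thus $(c_{ij}+c_{ji})\cos\theta=(1-c_{ij}c_{ji})\sin\theta$, which means that
$$\sin(\theta-\arctan c_{ij}-\arctan c_{ji})=0 .$$
Both $\theta$ and $\arctan c_{ij}+\arctan c_{ji}$ lie in $(0,\pi)$, so they are equal. ∎

Since $S/V\ge d/h$ and $\sum_i|K_i|=S/h^n$, Theorem 5 yields
$$I(P)\ge d^{\,n}\sum_i|K_i|\ge d^{\,n}\sum_i|L_i|,\qquad \sum_i\Omega(L_i)\ge s_d . \tag{8}$$

For the equality cases we use a standard observation.

**Lemma 6.** *Suppose that the facets of $P$ are congruent regular polygons or congruent regular simplices, and that all dihedral angles are equal. Then $P$ is regular.*

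*Proof.* Given two flags of $P$, there is an isometry $g$ that carries the first to the second and matches the outer normals of their facets. A facet adjacent to a given facet is determined, together with its outer normal, by the common ridge, the dihedral angle and its regular shape. So if $g$ maps a facet and its normal to a facet and its normal, it does the same for all adjacent facets. By connectedness, $gP=P$. Hence the symmetry group of $P$ is transitive on flags. ∎

## 3. Area and solid angle of a polygon

In Sections 3–5 we take $d=3$.

### Right triangles

For $0<x<\pi/2$ and $r\ge0$, let $\Delta(x,r)$ be the right triangle given in polar coordinates $(s,t)$ by
$$0\le t\le x,\qquad 0\le s\le r/\cos t .$$
Define $y\in[\pi/2-x,\pi/2)$ by $\cos y=\sin x/\sqrt{1+r^2}$. Then
$$\Omega(\Delta(x,r))=\int_0^x\Big(1-\frac{\cos t}{\sqrt{r^2+\cos^2t}}\Big)dt=x+y-\frac\pi2,$$
and the area of the triangle is
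$$a(x,y):=\frac{\tan x}{2}\Big(\frac{\sin^2x}{\cos^2y}-1\Big).$$
The pair $(x,y)$ ranges over the bounded convex set
$$U=\{(x,y):\ x<\pi/2,\ y<\pi/2,\ x+y\ge\pi/2\}.$$

Differentiation gives
$$a_x=\frac{\tan^2x\,(1+2\cos^2x)}{2\cos^2y}-\frac1{2\cos^2x},\qquad a_y=\frac{\sin^3x\,\sin y}{\cos x\,\cos^3y},$$
and
$$a_{xx}=\frac{\tan x\,(\sin^2y+2\cos^4x)}{\cos^2x\,\cos^2y},\qquad a_{yy}=\frac{\tan x\,\sin^2x\,(1+2\sin^2y)}{\cos^4y},$$
$$a_{xy}=\frac{\tan^2x\,(1+2\cos^2x)\sin y}{\cos^3y}.$$
Consequently
$$a_{xx}a_{yy}-a_{xy}^2=\frac{2\tan^4x\,(\sin^2y-\cos^2x)^2}{\cos^6y}.$$
The Hessian of $a$ is therefore positive definite in the interior of $U$, and $a$ is convex on $U$.

Fix an interior point $(x_0,y_0)$ of $U$, and let $r_0>0$ be the corresponding value of $r$. All constants in this section depend only on this point. Choose $\alpha,\beta,\gamma$ so that
$$G(x,y)=a(x,y)-\beta\Big(x+y-\frac\pi2\Big)-\alpha x-\gamma$$
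and its gradient vanish at $(x_0,y_0)$. Thus $\beta=a_y(x_0,y_0)$ and $\alpha=(a_x-a_y)(x_0,y_0)$. Since $\sin x_0>\cos y_0$ and $\sin y_0>\cos x_0$, we have $\beta>1$.

The function $G$ is convex on a bounded set and has a positive definite Hessian at its zero. So there is $c>0$ such that
$$G(x,y)\ge c\,\big((x-x_0)^2+(y-y_0)^2\big)\quad\text{on }U. \tag{9}$$
In particular, $G(x,\pi/2-x)=-\alpha x-\gamma$ is bounded below by a positive constant. Letting $x\to0$ and $x\to\pi/2$ gives
$$\gamma<0,\qquad 2\pi\alpha+4\gamma<0 . \tag{10}$$

### Polygons

For an integer $k\ge3$, put
$$D_k(L)=|L|-\beta\,\Omega(L)-2\pi\alpha-2k\gamma .$$

**Lemma 7.** *Let $L\subset\mathbb R^2$ be a bounded intersection of $k$ closed half-planes, possibly with empty interior. Then $D_k(L)\ge0$.*

*Moreover, there are $\varepsilon_0,C>0$ such that $D_k(L)\le\varepsilon<\varepsilon_0$ implies the following. The set $L$ is a polygon with exactly $k$ sides and with $0$ in its interior. The segments from $0$ to the vertices and the perpendiculars from $0$ to the sides cut $L$ into $2k$ right triangles. Each of them is a rotated or reflected copy of some $\Delta(x,r)$ with*
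$$|x-x_0|+|r-r_0|\le C\sqrt\varepsilon .$$

*Proof.* For a triangle $\Delta$ with a vertex at $0$ and angle $x$ there, put
$$E(\Delta)=|\Delta|-\beta\,\Omega(\Delta)-\alpha x-\gamma .$$
Then $E(\Delta(x,r))=G(x,y)\ge0$.

We first show that $E(\Delta)\ge0$ whenever the foot of the perpendicular from $0$ is not in the relative interior of the opposite side. In suitable polar coordinates, that side is
$$s(t)=\frac{r}{\cos(t_1+t)},\qquad 0\le t\le x,$$
where $t_1\ge0$ and $t_1+x<\pi/2$. We have
$$|\Delta|-\beta\,\Omega(\Delta)=\int_0^xH(s(t))\,dt,\qquad H(s)=\frac{s^2}2-\beta\Big(1-\frac1{\sqrt{1+s^2}}\Big).$$
The function $H$ decreases on $[0,\rho]$ and increases on $[\rho,\infty)$, where $\rho=\sqrt{\beta^{2/3}-1}$.

Since $s(t)$ is increasing, there is $t_0\in[0,x]$ with $s(t)\le\rho$ for $t<t_0$ and $s(t)\ge\rho$ for $t>t_0$. Put $s^*(t)=\rho\cos t_0/\cos t$. The ratio $\cos t/\cos(t_1+t)$ is nondecreasing in $t$. Hence, for $t>t_0$,
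$$s(t)\ge\rho\,\frac{s(t)}{s(t_0)}\ge s^*(t)\ge\rho ,$$
and for $t<t_0$ all three inequalities are reversed. In both cases $H(s(t))\ge H(s^*(t))$. It follows that
$$E(\Delta)\ge E(\Delta(x,\rho\cos t_0))\ge0 .$$

*Case 1: $0$ is an interior point of $L$.* Join $0$ to the vertices. Also draw the perpendicular to each side whose relative interior contains its foot. This cuts $L$ into $N\le2k$ triangles $\Delta_j$, each with $E(\Delta_j)\ge0$. Their angles at $0$ sum to $2\pi$, so
$$D_k(L)=\sum_{j=1}^NE(\Delta_j)+(2k-N)\,|\gamma|\ \ge0 .$$
If $D_k(L)<|\gamma|$, then $N=2k$. In that case $L$ has $k$ sides and every $\Delta_j$ is a right triangle. The remaining assertion follows from (9), because $r$ is a smooth function of $(x,y)$ near $(x_0,y_0)$. We take $\varepsilon_0$ so small that $C\sqrt{\varepsilon_0}<r_0/2$.

*Case 2: $L$ has interior points, but $0$ is not one of them.* Let $z_*$ be the point of $L$ nearest to $0$. Then $|z-z_*|\le|z|$ for all $z\in L$, so $D_k(L)\ge D_k(L-z_*)$.

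Choose interior points $z_m$ of $L$ with $z_m\to z_*$. For large $m$, the polygon $L-z_m$ has a side whose line is within $r_0/2$ of the origin. Case 1 gives $D_k(L-z_m)\ge\varepsilon_0$. Passing to the limit, $D_k(L)\ge\varepsilon_0$.

*Case 3: $L$ has empty interior.* Then $D_k(L)=2k\,G(\pi/k,\ \pi/2-\pi/k)$. By (9) this is at least a positive constant independent of $k$. We decrease $\varepsilon_0$ below that constant. ∎

## 4. Proofs of Theorems 1 and 2

Let $f,v>2$ be real and let $e=f+v-2$. We apply Section 3 with
$$x_0=\frac{\pi f}{2e},\qquad y_0=\frac{\pi v}{2e}.$$
Both numbers are less than $\pi/2$, and $x_0+y_0-\pi/2=\pi/e>0$. So $(x_0,y_0)$ is an interior point of $U$.

Put $a_0=a(x_0,y_0)$. The identity
$$4a(x,y)=\sin2x\,(\tan^2x\tan^2y-1)$$
shows that the right side of (2) equals $36ea_0$. The equation $G(x_0,y_0)=0$ reads
$$4ea_0=4\pi\beta+2\pi\alpha f+4\gamma e. \tag{11}$$

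Now let $P$ be any convex polyhedron, with $f_P$ faces, $e_P$ edges and $v_P$ vertices. Let $k_i$ be the number of sides of $F_i$, so that $\sum_i k_i=2e_P$. Take $K_i$ and $L_i$ from Theorem 5. Summing the definition of $D_{k_i}(L_i)$ and using (11), we obtain the identity
$$
\begin{aligned}
\frac{I(P)}9-4ea_0={}&\Big(\frac{I(P)}9-\sum_i|K_i|\Big)+\sum_i\big(|K_i|-|L_i|\big)+\sum_iD_{k_i}(L_i)\\
&+\beta\Big(\sum_i\Omega(L_i)-4\pi\Big)+Z,
\end{aligned} \tag{12}
$$
where
$$Z=-2\pi\alpha\,(f-f_P)-4\gamma\,(e-e_P). \tag{13}$$
By Theorem 5(a), (8) and Lemma 7, every term on the right of (12) other than $Z$ is nonnegative.

**Proof of Theorem 1.** By Euler's formula, $e-e_P=(f-f_P)+(v-v_P)$. Hence
$$Z=-(2\pi\alpha+4\gamma)(f-f_P)-4\gamma\,(v-v_P).$$
This is nonnegative by (10) and the hypotheses, which proves (2).

Suppose that equality holds. Then every term in (12) vanishes, so $f_P=f$ and $v_P=v$. By Lemma 7 with $\varepsilon=0$, each $L_i$ is a regular polygon centered at $0$, with inradius $r_0$ and with $k_i=\pi/x_0$ sides. By Theorem 5(a), the faces of $P$ are congruent regular polygons.

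Each of the $k_i$ inequalities defining $L_i$ gives a side, so $c_{ij}=r_0$ for all $i\sim j$. By Theorem 5(c), all dihedral angles are equal. Lemma 6 shows that $P$ is regular.

Conversely, let $P$ be a Platonic solid of inradius 1 with $f$ faces and $v$ vertices. The barycentric subdivision of its surface consists of $4e$ congruent right triangles. Each has angle $2\pi f/(4e)=x_0$ at the center of its face, and subtends the solid angle $\pi/e$ at the center of $P$. So each is a copy of $\Delta(x_0,r_0)$, and $S=4ea_0$. Since $V=S/3$, we get $I(P)=9S=36ea_0$. ∎

**Proof of Theorem 2.** Suppose that $e_P\le e$. Choose $f=2e/3$ and $v=e/3+2$. Then $x_0=\pi/3$ and $y_0=\pi/6+\pi/e$, and $36ea_0$ is the right side of (3).

Put $\tau=\sqrt3\tan y_0>1$. At $(x_0,y_0)$ the formulas for the first derivatives give
$$4a_x=1+3\tau^2,\qquad 4a_y=3\tau+\tau^3 .$$
Thus $4\alpha=(1-\tau)^3<0$.

Every face has at least three sides, so $f_P\le2e_P/3\le f$. Both terms in (13) are therefore nonnegative, and (12) gives (3).

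Equality forces $e_P=e$ and $f_P=f$, so all faces are triangles and $v_P=v$. By Theorem 1, equality then holds exactly when $P$ is regular.

Finally, a polyhedron with at most $v$ vertices has at most $3v-6$ edges, and (4) is (3) with $e=3v-6$. ∎

## 5. Stability: proof of Theorem 3

We use the relative form of Bonnesen's inequality [Fl]. Let $K$ and $L$ be planar convex bodies with interior points. Let $t_-$ be the largest $t$ such that $K$ contains a translate of $tL$. Let $t_+$ be the smallest $t$ such that a translate of $tL$ contains $K$. Then
$$|K|-2t\,V_1(K,L)+t^2|L|\le0\qquad\text{for }t_-\le t\le t_+ . \tag{14}$$

Put $\eta^2=I(P)-I(R)$ with $\eta\ge0$. Implied constants below depend only on $R$. It suffices to treat small $\eta$. Indeed, when $\eta$ is bounded below, (5) holds for any similar copy $P'\subset R$ and a large $C$, and both variances in (6) are at most $(\operatorname{diam}P)^2$.

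**The faces and dihedral angles are nearly those of $R$.** Apply (12) with the numbers $f,v$ of $R$. Its left side is $\eta^2/9$, and all terms on its right are nonnegative. So for each $i$,
$$D_{k_i}(L_i)\le\eta^2,\qquad 0\le|K_i|-|L_i|\le\eta^2 .$$
The faces of $R$ are regular $p$-gons of inradius $r_0$, where $p=\pi/x_0$. By Lemma 7, the $2k_i$ central angles of $L_i$ equal $\pi/p+O(\eta)$. They sum to $2\pi$, so $k_i=p$ when $\eta$ is small.

The same lemma shows that the vertices of $L_i$ lie within $O(\eta)$ of those of a regular $p$-gon of inradius $r_0$, and that $c_{ij}=r_0+O(\eta)$. Theorem 5(c) gives
$$\theta_{ij}=2\arctan r_0+O(\eta).$$
Here $2\arctan r_0$ is the angle between adjacent face normals of $R$.

Since $V_1(K_i,L_i)\le|K_i|$, inequality (14) gives
$$(t_\pm-1)^2\,|K_i|\le t_\pm^2\,\big(|K_i|-|L_i|\big).$$
As $|K_i|\ge|L_i|$ is bounded below, $t_\pm=1+O(\eta)$. Hence a translate of $K_i$ is within Hausdorff distance $O(\eta)$ of $L_i$. The two polygons have the same side normals, and their angles are close to those of a regular $p$-gon. So their corresponding vertices are also within $O(\eta)$.

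Let $P'=h^{-1}P$. We have shown that each face of $P'$ is congruent to a face of $R$ up to an error $O(\eta)$ in its vertices. Each dihedral angle of $P'$ equals that of $R$ up to $O(\eta)$.

**Assembling the faces.** Call a face of $P'$ and a face of $R$ *$\lambda$-matched* if their outer normals differ by at most $\lambda\eta$, and so do their vertices, taken in cyclic order. After a rigid motion of $P'$, one pair of faces is $O(1)$-matched.

Suppose that two faces are $\lambda$-matched. The position of a neighboring face depends smoothly on the common edge, the normal of the given face, the dihedral angle and the shape of the neighbor. So the neighbors across corresponding edges are $O(\lambda+1)$-matched.

Every face of either polyhedron is reached from the initial one in at most $f$ steps. Thus every face of $P'$ is $O(1)$-matched to a face of $R$, and conversely. This proves (5).

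It also shows that every edge length of $P'$ is within $O(\eta)$ of the edge length of $R$, and that every vertex of $P'$ is within $O(\eta)$ of a vertex of $R$. By (5), the centroids are within $O(\eta)$ of each other. Hence both variances of $P'$ are $O(\eta^2)$, and rescaling gives (6).

**Optimality.** Let $P_t=\operatorname{diag}(1+t,1,1)\,R$. The function $t\mapsto I(P_t)$ is smooth and has a minimum at $0$, so $I(P_t)-I(R)=O(t^2)$.

The covariance matrix of the uniform measure on $R$ is scalar. For every similar copy of $P_t$, two eigenvalues of the covariance matrix have ratio $(1+t)^2$. Near $R$, the covariance matrix of a convex body is a Lipschitz function of the body in the Hausdorff metric. So for small $t$, every similar copy of $P_t$ is at distance at least $c|t|$ from $R$. Hence (5) fails with any exponent smaller than 2. ∎

## 6. Higher dimensions: proof of Theorem 4

Again let $n=d-1\ge2$. The next lemma is a standard application of Steiner symmetrization.

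**Lemma 8.** *Every $n$-simplex $L\subset\mathbb R^n$ satisfies $\Omega(L)\le\Phi(|L|)$, with equality only if $L$ is regular and centered at $0$. The function $\Phi$ is strictly concave.*

*Proof.* Consider simplices of a fixed positive volume. If their diameters tend to infinity, their inradii tend to zero. Their intersections with any fixed ball then have volume tending to zero, so $\Omega\to0$. We also have $\Omega\to0$ if simplices of bounded diameter move off to infinity. Hence $\Omega$ attains its maximum at some simplex $L$.

Let $u,u'$ be two vertices of $L$. Let $\Pi$ be the hyperplane through $(u+u')/2$ and the remaining vertices. All chords of $L$ parallel to $u-u'$ have their midpoints on $\Pi$. Slide each line parallel to $u-u'$ along itself, so that $\Pi$ is carried to $(u-u')^\perp$. This map is affine and preserves volume.

It centers each chord at the point of its line nearest to $0$. Since the integrand of $\Omega$ is strictly decreasing in $|z|$, the map strictly increases $\Omega$ unless $\Pi=(u-u')^\perp$. By maximality, therefore, the origin and all remaining vertices are equidistant from $u$ and $u'$. This holds for every edge, so $L$ is regular and centered at $0$.

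Let $\varrho$ be the radial function of a centered regular simplex of volume 1. Polar coordinates give
$$\Phi'(a)=\frac1n\int_{\mathbb S^{n-1}}\varrho(u)^n\,\big(1+a^{2/n}\varrho(u)^2\big)^{-d/2}\,du ,$$
which is positive and strictly decreasing in $a$. ∎

Let $P$ be simplicial with at most $f$ facets. Each set $L_i$ of Theorem 5 is a simplex, a point or empty. By (8), Lemma 8, and the concavity of $\Phi$ with $\Phi(0)=0$,
$$s_d\le\sum_i\Omega(L_i)\le\sum_i\Phi(|K_i|)\le f\,\Phi\Big(\frac1f\sum_i|K_i|\Big)\le f\,\Phi\Big(\frac{I(P)}{d^{\,n}f}\Big).$$
This is the asserted inequality.

Suppose that equality holds. Then $P$ has exactly $f$ facets, all the volumes $|K_i|=|L_i|$ are equal, and each $L_i$ is a centered regular simplex. By Theorem 5(a), the facets of $P$ are congruent regular simplices. Every $c_{ij}$ equals the common inradius of the $L_i$, so all dihedral angles are equal by Theorem 5(c). Lemma 6 shows that $P$ is regular.

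Conversely, let $P$ be a regular simplicial polytope with $f$ facets and inradius 1. Each facet subtends the solid angle $s_d/f$ at the center, so $S=f\,\Phi^{-1}(s_d/f)$. Since $V=S/d$, we have $I(P)=d^{\,d-1}S$, and equality holds. ∎

**Scope.** Convexity is essential to the proof, since it gives the sign of the off-diagonal entries of $M$. We make no claim about non-convex polyhedra. In dimensions $d\ge4$, Theorem 4 answers Steiner's question for all simplicial regular polytopes. It does not cover the cubes, the 24-cell or the 120-cell.
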